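\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Col}{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Macroscopic limits of hard spheres]{A characterization of the macroscopic limits of a dilute hard-sphere gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The macroscopic limits of deterministic hard-sphere dynamics in $\R^d$, $d\ge3$, are determined for every scaling in which the volume fraction tends to zero. An evolving measure in phase space is a limit of motions with vanishing collisional transfer if and only if it conserves mass, momentum and energy locally. In particular, all bounded weak solutions of the Euler equations of a monatomic gas, entropy admissible or not, are such limits. Examples are given.
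\end{abstract}
\maketitle

\section{Introduction}

A gas of hard spheres of mass $m$ and diameter $\eps$ is observed macroscopically through its empirical measure in position and velocity. Hilbert's sixth problem asks for the laws which this measure obeys as $m,\eps\to0$. For random, nearly independent initial data and the Boltzmann--Grad scaling $\eps^{d-1}=m$, Lanford \cite{La} derived the Boltzmann equation for short times, see also \cite{GST,IP}. Deng, Hani and Ma \cite{DHM1} reached the whole lifespan of a regular solution. In \cite{DHM2} they obtained smooth solutions of the compressible Euler equations by letting the collision rate $\eps^{d-1}/m$ grow very slowly. For Hamiltonian dynamics with added noise, smooth Euler flows had been derived in \cite{OVY}.

These theorems identify the typical evolution while it is smooth. They leave open which evolutions are possible. The question matters because convex integration produces infinitely many weak solutions of the Euler equations with the same data \cite{DS,FKKM,CFKM,Fe}. The physical meaning of such solutions is under debate \cite{Ey}, and one might hope that Newton's laws rule out some of them. Two earlier works come closest. Dostoglou and Xue \cite{DX} obtained particular examples of non-uniqueness for the Euler system as limits of deterministic particle systems. Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS} proved large deviation bounds for hard spheres on a torus. Their lower bound shows that strong solutions of a biased Boltzmann equation are possible, for short times and in the Boltzmann--Grad scaling. They point out that no efficient way is known of biasing the initial data towards a given evolution.

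We determine all possible evolutions in $\R^d$, $d\ge3$. Consider motions in which the collisional transfer, that is, the transport of momentum and energy across the diameter of colliding balls, vanishes in the limit. Their limits are exactly the measures which satisfy the local conservation laws of mass, momentum and energy. No smoothness and no entropy condition is required, and the time interval is arbitrary. The result holds for every scaling with $\eps^d/m\to0$, so it covers the Boltzmann--Grad scaling and all dilute hydrodynamic scalings. This condition cannot be weakened.

The proof is a construction. Balls are arranged in moving lattices, which pass through each other because they are offset by suitable multiples of $\eps$. Two lattices with matching offsets collide exactly along a moving plane. Between collisions, the offsets are reset by auxiliary balls of negligible total mass. Exact collisions of balls on a lattice go back to the billiard-ball computer of Fredkin and Toffoli \cite{FT}, and the intermediate model is a lattice gas in the spirit of \cite{HPP}. The reset uses the classical displacement of hard rods which pass each other, cf.\ \cite{BDS}.

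The result concerns possibility and not likelihood. We obtain open sets of initial data, but no estimate of their measure. The plane and the torus are not treated, although periodic evolutions in $\R^d$ are included.

Section 2 states the problem and defines a family of trajectories. In Section 3 we show that they obey the hard-sphere dynamics and that they approximate every conservative evolution, which gives the main result, Theorem \ref{main}. Section 4 contains applications and examples.

\section{The family of motions}

Throughout, $d\ge3$ and $T>0$ are fixed.

\begin{definition}
A \emph{motion} with parameters $(m,\eps)$ is a finite family of continuous, piecewise affine curves $x_i:[0,T]\to\R^d$ with $|x_i-x_j|\ge\eps$ for $i\ne j$ and the following properties. There are finitely many contacts $|x_i(t)-x_j(t)|=\eps$, and none at $t=0$ or $t=T$. No ball touches two others at the same time. The velocities $v_i=\dot x_i$ change only at contacts, according to
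\begin{equation}\label{law}
v_i^+=v_i^--\big((v_i^--v_j^-)\cdot\omega\big)\omega,\qquad \omega=(x_i-x_j)/\eps .
\end{equation}
\end{definition}

A contact with $(v_i^--v_j^-)\cdot\omega=0$ is called grazing and changes nothing. The empirical measure and the \emph{collisional transfer} of a motion are
\begin{equation}\label{emp}
\mu_t=m\sum_i\delta_{(x_i(t),v_i(t^+))},\qquad
\K=m\eps\sum|v^+-v^-|\,(1+|v^+|+|v^-|),
\end{equation}
where $v_i(T^+)=v_i(T^-)$ and the last sum runs over all velocity jumps of all balls. The number $\K$ bounds the collisional part of the momentum and energy fluxes, cf.\ \cite{Se}. It tends to zero, for instance, if the total mass and the speeds are bounded and there are $o(1/\eps)$ collisions per ball. We consider any sequence of parameters with
\begin{equation}\label{dilute}
m_n\to0,\qquad \eps_n^d/m_n\to0 .
\end{equation}

A \emph{path} is a Borel family $f=(f_t)_{0\le t\le T}$ of nonnegative measures on $\R^d\times\R^d$ such that
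\[
\int_0^T\!\!\int_{|x|\le R}(1+|v|^3)\,df_t\,dt<\infty\qquad\text{for all }R.
\]
It is \emph{continuous} if $t\mapsto\int\zeta\,df_t$ is continuous for all $\zeta\in C_c(\R^{2d})$. It is \emph{conservative} if, in the sense of distributions on $(0,T)\times\R^d$,
\begin{equation}\label{cons}
\partial_t\int\psi\,f_t(x,dv)+\dv_x\int v\,\psi\,f_t(x,dv)=0
\quad\text{for }\psi\in\Psi=\{1,v_1,\dots,v_d,|v|^2\}.
\end{equation}
For two paths we set
\begin{align*}
\Delta_R(f,g)&=\sup_\zeta\Big|\int_0^T\!\!\int\zeta(t,x,v)(1+|v|^3)\,d(f_t-g_t)\,dt\Big|,\\
\Delta_R^\infty(f,g)&=\sup_t\sup_\zeta\Big|\int\zeta(x,v)\,d(f_t-g_t)\Big| .
\end{align*}
Here $\zeta$ is $1$-Lipschitz, bounded by $1$, and zero for $|x|\ge R$. In the second line it is also zero for $|v|\ge R$. We write $f^n\to f$ if $\Delta_R(f^n,f)\to0$ for all $R$. This is the weak convergence against continuous functions which have bounded support in $x$ and at most cubic growth in $v$. The convergence is \emph{uniform} if also $\Delta^\infty_R(f^n,f)\to0$ for all $R$.

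The problem reads: find all paths $f$ for which there are motions with parameters $(m_n,\eps_n)$ such that $\mu^n\to f$ and $\K_n\to0$.

Our construction uses a finite set of velocities $V=\{-J,\dots,J\}^d$, $J\ge1$. A \emph{type} is a quadruple $q=(v,w;v',w')$ in $V$ with
\begin{equation}\label{type}
v'=v-\alpha,\qquad w'=v-\beta,\qquad w=v-\alpha-\beta,
\end{equation}
where $(\alpha,\beta)$ is $(\pm e_i,e_j)$ or $(\pm(e_i-e_j),e_i+e_j)$ for some $i\ne j$. Note that $\alpha\perp\beta$ and $|\beta|^2\in\{1,2\}$. The reverse $(v',w';v,w)$ of a type is a type. Let $\gamma_q=1_{v'}+1_{w'}-1_v-1_w\in\R^V$. The following fact is standard for discrete velocity models, cf.\ \cite{BC}.

\begin{lemma}\label{span}
The vectors $\gamma_q$ span the space of all $Q\in\R^V$ with $\sum_p\psi(p)Q_p=0$ for $\psi\in\Psi$.
\end{lemma}

\begin{proof}
Every $\gamma_q$ lies in this space. Conversely, let $\phi\in\R^V$ be orthogonal to all $\gamma_q$. By the types of the first kind, the mixed differences of $\phi$ vanish, so $\phi(p)=\sum_i\phi_i(p_i)$. By those of the second kind, every second difference of $\phi_i$ equals every second difference of $\phi_j$, for $i\ne j$. So all second differences have one common value, and $\phi\in\spn\Psi$.
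\end{proof}

The input of the construction is a lattice gas. Let $\tau=T/K$ with an integer $K$, and put $t_k=k\tau$, $\theta=\tau^2$ and $Z_z=\tau(z+[0,1)^d)$ for $z\in\Z^d$.

\begin{definition}
A \emph{layer} is the measure $\theta\,1_{Z_z}(x-pt)\,dx\,\delta_p(dv)$, with $p\in V$, which is present from a time $t_k$ to a later time $t_{k'}$. An \emph{encounter} of type $q$ takes place in a cell at a time $t_k$, $0<k<K$. It ends two layers with velocities $v,w$ and starts two layers with velocities $v',w'$, all four of which occupy this cell at time $t_k$. A \emph{layer system} is a finite collection of layers and encounters in which every layer starts at time $0$ or at one encounter, and ends at time $T$ or at one encounter.
\end{definition}

Fix a layer system, a large integer $M$, and $\sigma=\tau/M$. We drop the index $n$ and put
\begin{equation}\label{h}
L=\lfloor\sigma(\theta/m)^{1/d}\rfloor,\qquad h=\sigma/L .
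\end{equation}
By \eqref{dilute}, $h\to0$, $m/h^d\to\theta$ and $\eps/h\to0$. A ball is said to have \emph{velocity} $p\in V$, \emph{site} $y\in h\Z^d$ and \emph{offset} $a\in\R^d$ if its center moves along
\begin{equation}\label{site}
y+\eps a+pt .
\end{equation}

\emph{Blocks.} Consider an encounter of type $q$ at time $t_k$. Its cell is divided into $M^d$ cubes $x_0+[0,\sigma)^d$, and each cube carries one \emph{block}, defined as follows. The linear form $s(l)=-2\beta\cdot l/|\beta|^2$ takes integer values on $\Z^d$. For $l\in\{0,\dots,L-1\}^d$ let
\[
t(l)=t_k+hs(l),\qquad z(l)=x_0+hl+hs(l)v .
\]
Let $X_l$ and $Y_l$ be the broken lines which pass through $z(l)$ at time $t(l)$, where $X_l$ changes its velocity from $v$ to $v'$ and $Y_l$ from $w$ to $w'$. Given an offset $a$, the balls of the block move along
\begin{equation}\label{block}
X_l(t)+\eps(a+\omega)\quad\text{and}\quad Y_l(t)+\eps a,\qquad\omega=-\alpha/|\alpha| .
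\end{equation}

A block has two incoming \emph{ports}, with velocities $v,w$, and two outgoing ports, with velocities $v',w'$. The sites of the port with velocity $p$ are
\[
z(l)-p\,t(l)=x_0-pt_k+hS_pl,\qquad S_pl=l+s(l)(v-p).
\]
Since $s(\alpha)=0$ and $s(\beta)=-2$, the integer matrix $S_p$ has determinant $1+s(v-p)=\pm1$. So these sites are exactly the points of $h\Z^d$ in the \emph{region}
\[
x_0-pt_k+S_p[0,\sigma)^d
\]
of the port. This region is a fundamental domain of $\sigma\Z^d$. If a layer starts at an encounter, the $M^d$ outgoing ports with its velocity are called its \emph{initial} ports. Its \emph{final} ports are defined likewise. The regions of the initial ports are disjoint, have total volume $\tau^d$, and lie within $C\sigma$ of the cell $Z_z$ of the layer. The same holds for the final ports. Here and below $C$ depends only on $d$ and $V$, unless stated otherwise.

\emph{Pieces.} The initial and final ports of a layer have different shapes, so the balls must be regrouped between two encounters. Let $\D_0$ consist of the vectors $e_i$ and $(e_i-e_j)/\sqrt2$, $i<j$. We choose two more unit vectors $b_1,b_2$, each parallel to an integer vector. The vector $b_1$ is not parallel to an element of $\D_0$ or to a nonzero difference $p-p'$ of velocities in $V$. The vector $b_2$ satisfies
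\begin{equation}\label{b2}
b_2\notin\spn(e,p-p')\qquad\text{for all }e\in\D_0\cup\{b_1\},\ p,p'\in V .
\end{equation}
This is possible because $d\ge3$. It follows that
\begin{equation}\label{b1}
b_1\notin\spn(b_2,p-p')\qquad\text{for all }p,p'\in V .
\end{equation}
No two vectors of $\D=\D_0\cup\{b_1,b_2\}$ are parallel.

Complete $b_1,b_2$ to a basis $b_1,\dots,b_d$ and fix a small $\kappa\in(0,\sigma)$. A \emph{box} is a set $\kappa\sum_i(j_i+[0,1))b_i$ with $j\in\Z^d$. A \emph{column} is the union of the boxes with given $j_2,\dots,j_d$. A line parallel to $b_1$ stays in one column, and a line parallel to $b_2$ meets at most one box of each column. The \emph{pieces} of a layer are the following sets.
\begin{enumerate}
\item A box contained in the region of an initial port and in that of a final port. It is born at the former and dies at the latter.
\item Any other nonempty intersection of a box with the region of an initial port. It is born at this port and lives until time $T$.
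\item Any other nonempty intersection of a box with the region of a final port. It lives from time $0$ and dies at this port.
\item If the layer has no ports, the nonempty intersections of boxes with $Z_z$. They live from time $0$ to time $T$.
\end{enumerate}
Thus the region of each port is partitioned into pieces, at most one in each box. Every site of a piece carries one ball with the velocity of the layer. At a port, birth and death of this ball occur at the corresponding time $t(l)$.

\emph{Offsets.} All offsets have the form $a=\sum_{e\in\D}a_ee$, and we keep track of the integer coordinates $a_e$. We write $a_1,a_2$ for the coordinates along $b_1,b_2$. The following positive integer parameters are used, each attached to one direction in $\D$:
\begin{itemize}
\item $A_e(c)$, attached to $e$, for each block $c$ and each $e\in\D$;
\item $\lambda(\pi,\Col)$, attached to $b_1$, for each port $\pi$ and column $\Col$ meeting its region;
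\item $\nu(P)$, attached to $b_2$, for each piece $P$.
\end{itemize}
The block $c$ has the offset $a=\sum_eA_e(c)e$ in \eqref{block}. Adding $\omega$ changes one coordinate in $\D_0$ by $\pm1$. This gives the coordinates of its four ports. A piece $P$ which lives from time $0$ starts with the offset $\nu(P)b_2$.

Offsets are changed by \emph{moves}, each of which alters one coordinate. Let $P$ lie in the column $\Col$. If $P$ is born at the port $\pi$ of a block $c$ at time $t_k$, then it makes two moves between $t_k$ and $t_{k+1}$:
\begin{enumerate}
\item[(i)] $a_1$ goes from $A_1(c)$ to $\lambda(\pi,\Col)$, jointly for all pieces of $\pi$ in $\Col$;
\item[(ii)] $a_2$ goes from $A_2(c)$ to $\nu(P)$.
\end{enumerate}
If $P$ dies at the port $\pi'$ of a block $c'$ at time $t_{k'}$, then it makes the following moves between $t_{k'-1}$ and $t_{k'}$:
\begin{enumerate}
\item[(iii)] the coordinates in $\D_0$ go, one at a time, to those of $\pi'$, and $a_1$ goes to $\lambda(\pi',\Col)$;
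\item[(iv)] $a_2$ goes from $\nu(P)$ to $A_2(c')$;
\item[(v)] $a_1$ goes from $\lambda(\pi',\Col)$ to $A_1(c')$, jointly for all pieces of $\pi'$ in $\Col$.
\end{enumerate}
In each interval $(t_k+\tau/4,\,t_k+3\tau/4)$ the moves are made one after another: first all moves (i), then all moves (ii), and so on. An offset which a piece has before or after a move, or throughout its life, is called a \emph{rest offset}. Each of its coordinates is $0$ or a parameter, possibly plus $\pm1$.

We list the parameters in the following order. First come the $\nu(P)$ of the pieces living from time $0$. Then, for $k=1,\dots,K-1$, come the $\lambda$ of the incoming ports at $t_k$, the $A_e$ of the blocks at $t_k$, the $\lambda$ of the outgoing ports at $t_k$, and the $\nu$ of the pieces born at $t_k$. Each parameter is taken much larger than all earlier ones. Then every move increases a coordinate, and the following property holds.
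\begin{enumerate}
\item[(G)] Let $a,a'$ be rest offsets and $\Gamma=\spn(e,p-p')$, where $e\in\D\cup\{0\}$ and $p,p'\in V$. If a parameter attached to a direction outside $\Gamma$ occurs in $a$ but not in $a'$, then $\dist(a-a',\Gamma)>1$.
\end{enumerate}
Indeed, the projection of $a-a'$ onto $\Gamma^\perp$ is then a nonconstant affine function of the parameters, and its last nonzero term dominates. There are only finitely many such functions.

\emph{Helpers.} A move is a succession of \emph{unit shifts} $a\mapsto a+e$, $e\in\D$. Suppose that the balls to be shifted have velocity $p$ and offset $a$. Fix a time $s_o$ and a speed $W$. For each line parallel to $e$ which contains one of their sites, let $y_\perp$ be its point nearest to the origin. We add one ball which, from time $0$ until its first collision, moves along
\begin{equation}\label{helper}
y_\perp+\eps a+pt-W(t-s_o)e .
\end{equation}
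In the frame moving with velocity $p$, it runs into a row of resting balls with coordinates $r_1>r_2>\cdots$ along $e$, at least $h$ apart. All collisions in the row are head-on and exchange the velocities. So the added ball stops at $r_1+\eps$, the first ball of the row takes over and stops at $r_2+\eps$, and so on. The last ball leaves with velocity $-We$. Afterwards the same sites are occupied, with the offset $a+e$.

The labels of the balls play no role, and we call \emph{helper} whichever ball of the row is moving in this frame. It is ahead of \eqref{helper} by $O(\eps/h)$ at most. A unit shift uses $O(h^{1-d})$ helpers, because its sites lie in a bounded set and $e$ is parallel to an integer vector.

The list of all unit shifts $o$ is finite and does not depend on $n$. We choose their times $s_o$ in the order of execution, and $\eta_0>0$ such that the windows $[s_o-\eta_0,s_o+\eta_0]$ are disjoint and lie in the prescribed intervals. Finally $W$ is taken large. This completes the definition of the trajectories. The data are chosen in this order: the layer system, $M$, $\kappa$, the parameters, the times $s_o$, and $W$. None of them depends on $n$. Constants in $O(\cdot)$ terms involving $h$ or $\eps$ may depend on all of them.

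\section{Admissibility and convergence}

Two properties of the construction have to be established.
\begin{enumerate}
\item Admissibility. The trajectories form a motion, that is, no contact occurs which would disturb them.
\item Approximation. Every conservative path is close to the empirical measure of such trajectories.
\end{enumerate}
The first property is proved in the next three lemmas.

\begin{lemma}\label{sep}
Let $\Gamma\subset\R^d$ be a subspace spanned by integer vectors, and let $a\in\R^d$. If $\eps/h$ is small enough, then for all $y\in h\Z^d$
\[
\dist(y+\eps a,\Gamma)=\eps\dist(a,\Gamma)\quad\text{if }y\in\Gamma,\qquad
\dist(y+\eps a,\Gamma)>\eps\quad\text{if }y\notin\Gamma .
\]
\end{lemma}

\begin{proof}
The first statement is clear. The projection of $\Z^d$ onto $\Gamma^\perp$ is discrete. So for $y\notin\Gamma$ the distance is at least $c_\Gamma h-\eps|a|$ with $c_\Gamma>0$.
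\end{proof}

\begin{lemma}\label{lblock}
If $\eps/h$ is small enough, the balls \eqref{block} never overlap, and none touches two others at the same time. The two balls with index $l$ collide at time $t(l)$ according to \eqref{law}. All other contacts are grazing and isolated in time.
\end{lemma}

\begin{proof}
We have $\beta\cdot v'=\beta\cdot v$ and $\beta\cdot w=\beta\cdot w'=\beta\cdot v-|\beta|^2$. Therefore, for all $t$,
\begin{align*}
\beta\cdot X_l(t)&=\beta\cdot x_0+(\beta\cdot v)(t-t_k)-\tfrac12|\beta|^2(t(l)-t_k),\\
\beta\cdot Y_l(t)&=\beta\cdot X_l(t)-|\beta|^2(t-t(l)).
\end{align*}
Let $l\ne l'$. If $t(l)=t(l')$, then $X_l-X_{l'}=Y_l-Y_{l'}=h(l-l')$. Otherwise $|t(l)-t(l')|\ge h$, and the $\beta$-components differ. In both cases
\begin{equation}\label{same}
|X_l-X_{l'}|\ge h/2,\qquad|Y_l-Y_{l'}|\ge h/2 .
\end{equation}

It remains to study $\xi(t)=X_l(t)-Y_{l'}(t)+\eps\omega$ for arbitrary $l,l'$. Put $\bar t=(t(l)+t(l'))/2$. Since $\omega\perp\beta$, we have $\beta\cdot\xi=|\beta|^2(t-\bar t)$. So $|\xi|\le\eps$ is possible only if $|t-\bar t|\le\eps$.

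Suppose first that $t(l)=t(l')$. As $v-w=\alpha+\beta$ and $v'-w'=\beta-\alpha$,
\[
\xi=h(l-l')+\big(\eps+|\alpha|\,|t-\bar t|\big)\omega+(t-\bar t)\beta .
\]
For $l\ne l'$ and $|t-\bar t|\le\eps$ this gives $|\xi|\ge h-C\eps>\eps$. For $l=l'$ it gives $|\xi|\ge\eps$, with equality only at $t=t(l)$. There $\xi=\eps\omega$ and $(v-w)\cdot\omega=-|\alpha|$. So \eqref{law} yields the velocities $v-\alpha=v'$ and $w+\alpha=w'$.

Suppose next that $t(l)\ne t(l')$ and $|t-\bar t|\le\eps<h/2$. Then exactly one of the two balls has already collided. Their relative velocity is $v'-w=\beta$ or $v-w'=\beta$, so $X_l-Y_{l'}\in y+\R\beta$ with $y\in h\Z^d$. If $y\notin\R\beta$, then $|\xi|>\eps$ by Lemma \ref{sep}. If $y\in\R\beta$, then $|\xi|^2=|X_l-Y_{l'}|^2+\eps^2$. A contact then occurs only at $t=\bar t$, and it is grazing because $\beta\perp\omega$.

At every contact found above, $X_l(t)=Y_{l'}(t)$. By \eqref{same}, a ball has at most one partner at a time.
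\end{proof}

\begin{lemma}\label{adm}
If $M$, $W$ and $n$ are large enough, the trajectories of Section 2 form a motion. Its speeds are bounded independently of $n$, and $\K=O(\eps)$. The helpers have total mass $O(h)$. So do the balls which are in a non-grazing contact at any one time.
\end{lemma}

\begin{proof}
We have $|t(l)-t_k|\le C\sigma<\tau/4$ for large $M$. So no move takes place while a block collides, and the pieces of the block then have the offsets of its ports.

We first locate the helpers. There is an $R_0$, independent of $W$ and $n$, such that the balls of all pieces stay in $\{|x|\le R_0\}$, and the helpers of a unit shift $o$ with direction $e_o$ satisfy
\[
|x+W(t-s_o)e_o|\le R_0 .
\]
If $W\eta_0>2R_0+1$, these helpers are away from all pieces outside the window of $o$, and the shift is completed inside the window. For $o\ne o'$, either $e_o=e_{o'}$ or the two directions are linearly independent. As $s_o\ne s_{o'}$, in both cases
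\[
\inf_{t\in\R}|(t-s_o)e_o-(t-s_{o'})e_{o'}|>0 .
\]
So for large $W$, helpers of different unit shifts never meet.

Next consider a move in direction $e$ of balls with velocity $p$, starting at the rest offset $a$. During the move these balls and their helpers stay on the lines $y+\eps a+pt+\R e$, where $y$ runs over their sites. Distinct lines are more than $\eps$ apart by Lemma \ref{sep}. Any other living piece $P'$ has a velocity $p'$ and a rest offset $a'$. The position of a point of such a line, relative to the ball of $P'$ with site $y'$, lies in
\[
y-y'+\eps(a-a')+\Gamma,\qquad\Gamma=\spn(e,p-p').
\]
By Lemma \ref{sep} there is no contact if $\dist(a-a',\Gamma)>1$ or if $y-y'\notin\Gamma$. There are three cases.

In a move (iii), the parameter $\nu(P)$ occurs in $a$ and not in $a'$. Also $b_2\notin\Gamma$ by \eqref{b2}. So (G) applies.

In a move (ii) or (iv), $e=b_2$ and $a_1$ is a parameter $\lambda(\pi,\Col)$. By \eqref{b1}, (G) applies unless $a'_1$ is the same parameter. In that case $P'$ belongs to the same port and lies in another box of the same column. Then $p=p'$ and $y-y'\notin\R b_2=\Gamma$.

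In a move (i) or (v), $e=b_1$ and $a_2=A_2(c)$ for a block $c$, say at time $t_k$ and with corner $x_0$. By \eqref{b2}, (G) applies unless $a'_2=A_2(c)$. In that case $P'$ belongs to a port of $c$. If this is the port being moved, then $P'$ lies in another column, $p=p'$, and $y-y'\notin\R b_1=\Gamma$. If it is another port, then $p\ne p'$. The lines lie within $C\sigma+O(\eps)$ of $x_0+p(t-t_k)+\R b_1$, and the balls of $P'$ lie within $C\sigma+O(\eps)$ of $x_0+p'(t-t_k)$. Since $|t-t_k|\ge\tau/4$, their distance is at least
\[
\tfrac\tau4\dist(p-p',\R b_1)-C\sigma-O(\eps).
\]
This exceeds $\eps$ for large $M$ and $n$, by the choice of $b_1$.

Finally consider two balls which both have rest offsets $a,a'$, with velocities $p,p'$. If they belong to the same piece, they are at least $h$ apart. Otherwise take $\Gamma=\R(p-p')$, which contains neither $b_1$ nor $b_2$. By (G) and Lemma \ref{sep}, the balls do not touch unless $a_1=a'_1$ and $a_2=a_2'$. The second equality forces $a_2=A_2(c)$ for some block $c$. If $a_1$ is a parameter $\lambda(\pi,\Col)$, the balls have the same velocity and offset and different sites, so they do not touch. If $a_1=A_1(c)$, both balls follow the curves \eqref{block} of $c$, and Lemma \ref{lblock} applies.

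Thus the only contacts are those of Lemma \ref{lblock} and the head-on collisions in the unit shifts. None occurs at $t=0$ or $t=T$, when every piece $P$ has $a_2=\nu(P)$. Hence the trajectories form a motion.

There are $O(h^{-d})$ non-grazing contacts, so $\K=O(m\eps h^{-d})=O(\eps)$. There are $O(h^{1-d})$ helpers. At any one time, at most $L^{d-1}$ pairs collide in a block, and at most one pair collides on each line of a unit shift. Since $mh^{1-d}=O(h)$, the bounds on the masses follow.
\end{proof}

We turn to the approximation property. A family of functions $F_p(t,x)\ge0$, indexed by finitely many velocities $p$, is identified with the path $\sum_pF_p\,dx\,\delta_p(dv)$.

\begin{lemma}\label{disc}
Let $f$ be a conservative path and $R,\eta>0$. There are a set $V_\delta=\delta\{-J,\dots,J\}^d$ and nonnegative, Lipschitz, compactly supported functions $F_p$ on $[0,T]\times\R^d$, $p\in V_\delta$, such that $\Delta_R(F,f)\le\eta$ and
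\begin{equation}\label{dvm}
(\partial_t+p\cdot\nabla)F_p=Q_p,\qquad\sum_p\psi(p)Q_p=0\quad\text{for }\psi\in\Psi,
\end{equation}
with smooth, compactly supported $Q_p$. If $f$ is continuous, we can also achieve $\Delta_R^\infty(F,f)\le\eta$. If all $f_t$ have mass at most $m_*$ and $\int_0^T\!\int|v|^3df_t\,dt<\infty$, we can also achieve that $F$ has mass at most $m_*+\eta$.
\end{lemma}

\begin{proof}
For $\Lambda<1$ let $\tilde f_t$ be the image of $f_{T/2+\Lambda(t-T/2)}$ under $(x,v)\mapsto(x/\Lambda,v)$. It is conservative on an open interval containing $[0,T]$. Let $G=\varphi*\tilde f$, where $\varphi(t,x)$ is a smooth probability density with small support. For $\Lambda$ near $1$ and a small enough support, $\Delta_R(G,f)$ is small. So is $\Delta_R^\infty(G,f)$ if $f$ is continuous. We fix $\Lambda$ and $\varphi$.

For an integer $j\ge1$ put $\delta=1/j$ and $J=j^2$. For $v\in[-j,j]^d$ let $[v]\in V_\delta$ be obtained by rounding each coordinate towards zero, and let $[v]=0$ for all other $v$. Then $|[v]|\le|v|$, and $[v]\to v$ as $j\to\infty$. The functions
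\[
G_p=\varphi*\int1_{\{[v]=p\}}\,\tilde f(\cdot,dv)
\]
are smooth and nonnegative. By dominated convergence, the path $(G_p)$ tends to $G$ in $\Delta_R$ and $\Delta_R^\infty$. By \eqref{cons}, the defects $\varrho_\psi=\sum_p\psi(p)(\partial_t+p\cdot\nabla)G_p$ equal
\[
\partial_t\varphi*\int\big(\psi([v])-\psi(v)\big)\tilde f(\cdot,dv)
+\sum_i\partial_i\varphi*\int\big([v]_i\psi([v])-v_i\psi(v)\big)\tilde f(\cdot,dv).
\]
They tend to zero locally uniformly as $j\to\infty$. Under the last hypothesis of the lemma they also tend to zero in $L^1([0,T]\times\R^d)$.

The $d+2$ functions of $\Psi$ are linearly independent on $V_0=\{0,-e_1,e_1,\dots,e_d\}\subset V_\delta$. Let $c_\psi$ be the dual basis, extended by zero outside $V_0$. It does not depend on $j$. Let $0\le\chi(x)\le1$ be a smooth, compactly supported function which equals $1$ on $\{|x|\le R+T\max_{V_\delta}|p|+1\}$. Put
\[
H_p=G_p\,p\cdot\nabla\chi+\chi\sum_{\psi\in\Psi}\varrho_\psi c_\psi(p),\qquad
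Q_p=(\partial_t+p\cdot\nabla)(\chi G_p)-H_p .
\]
Then $Q$ satisfies the second condition in \eqref{dvm}. The source $H$ is removed by adding freely moving mass:
\[
g_p(t,x)=\int_0^tH_p^-(t',x+(t'-t)p)\,dt'+\int_t^TH_p^+(t',x+(t'-t)p)\,dt' ,
\]
where $H^\pm_p\ge0$ are the positive and negative parts. The function $g_p$ is nonnegative, Lipschitz and compactly supported, and $(\partial_t+p\cdot\nabla)g_p=-H_p$. Hence $F_p=\chi G_p+g_p$ satisfies \eqref{dvm}.

For $|x|\le R$ the term with $\nabla\chi$ does not contribute to $g_p$. The other term involves only $p\in V_0$ and the values of $\varrho_\psi$ on $\{|x|\le R+T\}$. So $g$ is uniformly small on $\{|x|\le R\}$ for large $j$, which proves the bounds on the distances. Under the last hypothesis, the mass of $F$ is at most $m_*+\sum_p\|H_p\|_{L^1}$. The sum is small if we first take $j$ large and then $\|\nabla\chi\|_\infty$ small.
\end{proof}

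The change of variables $t\mapsto\delta t$, $v\mapsto v/\delta$ preserves the hard-sphere dynamics and turns $V_\delta$ into $V$. So it suffices to treat \eqref{dvm} for $p\in V$.

\begin{lemma}\label{layers}
Let $F$ be as in Lemma \ref{disc}, with velocities in $V$. For small $\tau$ there is a layer system whose densities $F^\tau_p$ are supported in a fixed bounded set and satisfy $|F^\tau_p-F_p|\le C_1\sqrt\tau$. For $0<k<K$, the layers starting or ending at $t_k$ have total mass at most $C_1\tau$. The constant $C_1$ does not depend on $\tau$.
\end{lemma}

\begin{proof}
By Lemma \ref{span}, $Q=\sum_qr_q(t,x)\gamma_q$ with smooth, compactly supported $r_q$. Moving the negative parts to the reversed types, we may assume instead that the $r_q$ are nonnegative and Lipschitz. At time $t_k$, $0<k<K$, we prescribe
\[
N(k,z,q)=\lfloor\tau\,r_q(t_k,\tau z)/\theta\rfloor
\]
encounters of type $q$ in the cell $Z_z$. Take $R_1$ so large that all lines $x+pt$ with $|x|\ge R_1$ and $p\in V$ stay at distance at least $1$ from the supports of $F$ and $r_q$.

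Let $N_k(z,p)$ be the number of layers on $Z_z+pt$ between $t_k$ and $t_{k+1}$. We set it to zero for $|\tau z|\ge R_1$, where no encounter is prescribed. For $|\tau z|<R_1$ we define
\begin{align*}
N_0(z,p)&=\lceil(F_p(0,\tau z)+\sqrt\tau)/\theta\rceil,\\
N_k(z,p)&=N_{k-1}(z,p)+\sum_qN(k,z+kp,q)\,\gamma_q(p).
\end{align*}
This recursion is a Riemann sum for \eqref{dvm} along the line $\tau z+pt$. The rounding errors add up to $O(K\theta)=O(\tau)$. Hence
\[
\theta N_k(z,p)=F_p(t_k,\tau z+pt_k)+\sqrt\tau+O(\tau)\qquad\text{for }|\tau z|<R_1 .
\]
The encounters at one time use at most $O(\tau/\theta)$ of these layers. For small $\tau$ this is less than $N_{k-1}(z,p)$. So they can be supplied with distinct layers that were present before, and we obtain a layer system. The stated bounds follow from the last display and the definition of $N(k,z,q)$.
\end{proof}

The last lemma shows that the grazing and simultaneous contacts of the construction are harmless.

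\begin{lemma}\label{open}
Let $(x_i)$ be a motion and $\eta>0$. Every initial datum close enough to its own starts a motion $(\tilde x_i)$ with $|\tilde x_i-x_i|\le\eta$ and $|\tilde\K-\K|\le\eta$. Moreover, $\tilde v_i(t)$ is within $\eta$ of $v_i(t)$, or else within $\eta$ of one of the two velocities of ball $i$ at a contact that occurs within $\eta$ of $t$.
\end{lemma}

\begin{proof}
Away from the finitely many contact times, all distances exceed $\eps$ and nearby data move freely. At a contact time, the touching balls form disjoint pairs. Speeds are bounded by conservation of energy. So in a short interval around this time, nearby data evolve as free balls and isolated pairs.

An isolated pair has at most one contact. If the given contact is not grazing, its time and outcome depend continuously on the data. If it is grazing, then a nearby pair either does not touch or touches with a small normal relative velocity, and its velocity jump is small by \eqref{law}. In both cases the state at the end of the interval is close to the given one. The lemma follows by induction over the contact times.
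\end{proof}

We can now solve the problem stated in Section 2.

\begin{theorem}\label{main}
Let $d\ge3$, let $(m_n,\eps_n)$ satisfy \eqref{dilute}, and let $f$ be a path. The following statements are equivalent.
\begin{enumerate}
\item[(a)] The path $f$ satisfies the conservation laws \eqref{cons}.
\item[(b)] There are motions with parameters $(m_n,\eps_n)$ such that $\mu^n\to f$ and $\K_n\to0$.
\end{enumerate}
If {\rm(a)} holds, there are nonempty open sets $U_n$ of initial data such that every choice of data in $U_n$ gives motions as in {\rm(b)}. If $f$ is continuous, the convergence can be made uniform. If the $f_t$ are probability measures, $\int_0^T\!\int|v|^3df_t\,dt<\infty$, and the $1/m_n$ are integers, then the $n$-th motion can be taken to have exactly $1/m_n$ balls.
\end{theorem}

\begin{proof}
Assume (b). Let $\phi\in C_c^\infty((0,T)\times\R^d)$ and $\psi\in\Psi$. The function $m\sum_i\phi(t,x_i)\psi(v_i)$ vanishes at $t=0$ and $t=T$, and $\psi(v_i)+\psi(v_j)$ is conserved at a collision of $i$ and $j$. Hence
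\[
\int_0^T\!\!\int\psi\,(\partial_t+v\cdot\nabla)\phi\,d\mu_t\,dt
=-m\sum\big(\phi(t,x_i)-\phi(t,x_j)\big)\big(\psi(v_i^+)-\psi(v_i^-)\big),
\]
where the sum runs over the collisions. The right side is bounded by $\|\nabla\phi\|_\infty\K$. In the limit we obtain \eqref{cons}.

Assume (a), and fix $R$ and $\eta$. Take $F$ from Lemma \ref{disc}, rescale its velocities to $V$, take a layer system from Lemma \ref{layers}, and let $\mu^n$ belong to the motions of Lemma \ref{adm}. We compare $\mu^n$ with $F^\tau$ in the norm
\[
\|f-g\|=\sup_t\sup\Big\{\Big|\int\zeta\,d(f_t-g_t)\Big|:\ |\zeta|\le1,\ \operatorname{Lip}\zeta\le1\Big\}.
\]
The helpers have mass $O(h)$ and bounded speeds, so they do not affect any limit. Every living site carries exactly one other ball, which is within $O(\eps)$ of $y+pt$. Since $m/h^d\to\theta$, a living piece $P$ with velocity $p$ contributes $\theta1_P(x-pt)\,dx\,\delta_p$ in the limit.

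The regions of the initial ports of a layer fill its cell up to a symmetric difference of volume $C\tau^d/M$, and so do those of the final ports. The boxes which meet the boundary of one of these regions have total volume at most $C\tau^d\kappa/\sigma$. Therefore, if a layer has both initial and final ports, its pieces of the second and third kind have total volume at most $C\tau^d(1/M+\kappa/\sigma)$. For every layer, the remaining pieces fill the cell up to a volume of the same order and have the lifetime of the layer. The only exception occurs for $|t-t_k|\le C\sigma$ and concerns the layers starting or ending at $t_k$, whose mass is at most $C_1\tau$. It follows that
\[
\limsup_{n\to\infty}\|\mu^n-F^\tau\|\le CC_1\tau+C_2\Big(\frac1M+\frac\kappa\sigma\Big),
\]
where $C_2$ depends only on the layer system.

Apart from the helpers, all velocities lie in the fixed set $V$. So this norm controls $\Delta_R$, $\Delta_R^\infty$ and the total mass, also in the original variables. Choosing first $\tau$, then $M$, and then $\kappa$, we obtain for all large $n$
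\begin{equation}\label{goal}
\Delta_R(\mu^n,f)\le3\eta,\qquad\K_n\le\eta,
\end{equation}
and also $\Delta_R^\infty(\mu^n,f)\le3\eta$ if $f$ is continuous.

Under the last hypothesis of the theorem, we carry out the construction for $(1-\eta')f$ with a small $\eta'>0$. By the mass bound in Lemma \ref{disc}, we can arrange that the total mass is less than $1$ for large $n$. The missing balls are placed at rest on a grid of spacing $2\eps_n$, outside $\{|x|\le R\}$ and away from all trajectories.

By Lemma \ref{open}, the same bounds hold with $2\eta$ in place of $\eta$ on a neighborhood of the initial datum. For $\Delta_R^\infty$ we use here that the balls in a non-grazing contact at any one time have mass $O(h)$.

Now take $R=j$ and $\eta=1/j$ for $j=1,2,\dots$. We obtain an increasing sequence $n_j$ and open sets $U_n^j$, $n\ge n_j$, on which these bounds hold. Put $U_n=U_n^j$ for $n_j\le n<n_{j+1}$, and choose the finitely many remaining sets arbitrarily. This proves (b) and the additional statements.
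\end{proof}

Almost every datum in $U_n$ leads to a motion without grazing or simultaneous contacts \cite{Al,GST}. The condition $\eps_n^d/m_n\to0$ is necessary for the theorem. Indeed, if $m_n\to0$ and $\eps_n^d/m_n\ge c>0$ along a subsequence, then the spatial density of every limit is at most $C/c$, since the balls are disjoint. A gas at rest with a larger constant density is conservative but is not a limit.

\section{Examples}

The Euler equations of a monatomic ideal gas with density $\rho$, velocity $u$ and temperature $\vartheta$ are
\begin{equation}\label{euler}
\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla(\rho\vartheta)=0,\\
&\partial_tE+\dv\big((E+\rho\vartheta)u\big)=0,\qquad E=\tfrac12\rho|u|^2+\tfrac d2\rho\vartheta .
\end{aligned}
\end{equation}
Let $\mathcal M_{u,\vartheta}$ be the Gaussian probability measure with mean $u$ and covariance $\vartheta I$.

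\begin{corollary}\label{ceuler}
Let $d\ge3$ and assume \eqref{dilute}. Let $\rho\ge0$, $u$, $\vartheta\ge0$ solve \eqref{euler} in the sense of distributions, with $\rho(1+|u|^3+\vartheta^{3/2})\in L^1_{\rm loc}([0,T]\times\R^d)$. Then there are motions with $\K_n\to0$ whose empirical measures converge to $\rho\,dx\,\mathcal M_{u,\vartheta}(dv)$. In particular, their densities of mass, momentum and energy converge weakly to $\rho$, $\rho u$ and $E$.
\end{corollary}

\begin{proof}
The moments of $\rho\mathcal M_{u,\vartheta}$ against $v\otimes v$ and $\frac12|v|^2v$ are $\rho u\otimes u+\rho\vartheta I$ and $(E+\rho\vartheta)u$. So \eqref{cons} is \eqref{euler}, and Theorem \ref{main} applies.
\end{proof}

The corollary covers every bounded weak solution on $\R^d$, periodic ones included, and hence those obtained by convex integration. It also covers shocks which violate the second law. For $d=3$ take the stationary state
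\[
(\rho,u,\vartheta)=\Big(2,\tfrac{\sqrt5}2e_1,\tfrac74\Big)\quad\text{for }x_1<0,\qquad
(\rho,u,\vartheta)=\big(1,\sqrt5\,e_1,1\big)\quad\text{for }x_1>0 .
\]
On both sides the normal fluxes of mass, momentum and energy are $\sqrt5$, $6e_1$ and $5\sqrt5$. So this is a weak solution. The specific entropy $\log(\vartheta^{3/2}/\rho)$ drops as the gas crosses the shock, because $(7/4)^{3/2}>2$. The corresponding path is continuous. It is therefore a uniform limit of hard-sphere motions on any finite time interval.

Theorem \ref{main} applies in the same way to kinetic equations. Every nonnegative solution of the Boltzmann equation with any kernel, of the Landau equation or of the BGK model is a limit, provided that it obeys \eqref{cons} and has locally integrable third moments. So is its time reversal $f(T-t,x,-v)$.

Finally, let $g$ be any probability measure on $\R^d$ with mean zero, $\int|v|^2dg=d$, and a finite third moment. An example is given by two beams with velocities $\pm\sqrt d\,e_1$. The spatially homogeneous path
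\[
f_t=dx\,\big((1-t/T)\,\mathcal M_{0,1}+(t/T)\,g\big)
\]
is conservative and continuous. Thus a dilute hard-sphere gas which is macroscopically in equilibrium at time $0$ can have the velocity distribution $g$ at any prescribed time $T>0$.

\end{document}
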